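\documentclass[11pt,a4paper,twoside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,booktabs}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\GL}{\mathit{GL}}
\newcommand{\Nm}{\mathrm{N}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}
\title[Elliptic Dedekind sums and $K_{4j}(\Z)$]{Elliptic Dedekind sums in $K_2$, Bianchi period polynomials and the triviality of $K_{4j}(\Z)$ for $j\le 10$}
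\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{19D50, 11R18, 11R70, 11G16, 11F20, 11F67}
\keywords{K-theory of integers, Kummer--Vandiver conjecture, elliptic units, Steinberg symbols, Dedekind sums, modular symbols}

\begin{abstract}
Using Steinberg symbols of elliptic units, we pass from even ideal classes of cyclotomic fields to period polynomials for $\GL_2$ of the Eisenstein integers. We deduce that $K_{4j}(\Z)=0$ for $1\le j\le 10$, which was known for $j\le 2$. We also show that, for odd $n\ge3$, every prime factor of the order of $K_{2n-2}(\Z)$ is less than $2^{n^3/12}$. The previous bounds were doubly exponential.
\end{abstract}

\maketitle

Let $n\ge 3$ be an odd integer. The group $K_{2n-2}(\Z)$ is finite of odd order, and its vanishing for all such $n$ is equivalent to the Kummer--Vandiver conjecture (see \cite{Kurihara} and \S VI.10 of \cite{Weibel}). Two cases have been settled. Rognes \cite{Rognes} proved that $K_4(\Z)=0$, after work of Lee and Szczarba \cite{LS} and of Soul\'e \cite{SouleK4}. Dutour Sikiri\'c, Elbaz-Vincent, Kupers and Martinet \cite{DEKM} proved that $K_8(\Z)=0$ by enumerating cells of Voronoi complexes. In Theorem \ref{main} below we obtain the next eight cases:
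\[
K_{12}(\Z)=K_{16}(\Z)=K_{20}(\Z)=\dots=K_{40}(\Z)=0 .
\]
This completes the determination of $K_m(\Z)$ for $m\le 43$.

For arbitrary $n$, Soul\'e \cite{Soule} used perfect forms to show that a prime $p$ dividing the order of $K_{2n-2}(\Z)$ satisfies $\log p\le n^{224n^4}$. Recent work of de la Torre Dur\'an \cite{Torre} lowers this to $\log p\le \exp(O(n^2\log n))$. In Theorem \ref{bound} we remove one exponential:
\[
\log_2 p< n^3/12 .
\]
Our bound concerns the prime factors only, whereas those of \cite{Soule,Torre} apply to the order of the group, away from small primes. We do not prove the Kummer--Vandiver conjecture itself; Remark \ref{limits} explains where the argument stops.

The earlier results all rest on the homology of $\GL_N(\Z)$, with $N$ growing with $n$. Deng \cite{Deng} has now proved the rational vanishing conjectured for these groups by Church, Farb and Putman, but a rational statement does not control their torsion. We work instead with the single group $\GL_2(\cO)$, where $\cO$ is the ring of Eisenstein integers, and let the weight grow. An even ideal class of order $p$ in $\Q(\mu_{3p})$ gives a linear form on a group $K_2$. Applied to symbols of elliptic units, this form yields a period polynomial $P$ modulo $p$. The polynomial satisfies the Hecke relation of an Eisenstein series at a prime $\pi$, up to a constant term, which is the symbol of $\pi$ with an elliptic unit. When this unit is not a $p$-th power, the Chebotarev theorem makes the constant term non-zero for some $\pi$, and so $P\ne0$. But an elementary argument shows that $P=0$ in low weights. The condition on the unit is supplied by induction on the weight.

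Modular symbols with values in $K_2$ are not new. For cyclotomic units they come from McCallum and Sharifi \cite{MS}, Busuioc \cite{Busuioc} and Sharifi \cite{Sharifi}. Goncharov \cite{Goncharov} related elliptic units to Bianchi modular symbols over the Gaussian and Eisenstein integers, and the idea of deriving the three-term relation from a reciprocity law on the elliptic curve is his. Hecke equivariance for cocycles of this kind was proved by Sharifi and Venkatesh \cite{SV} and, over imaginary quadratic fields, by Lecouturier, Sharifi, Shih and Wang \cite{LSSW}. Calegari and Venkatesh \cite{CV} related $K_2$ to the homology of Bianchi groups. What we add is the constant term at level one, its use to prove that $P\neq0$, and the vanishing of odd period polynomials. We prove the relations that we need directly.

\smallskip
{\bfseries Organization of paper:} In \S\ref{sec1} we show that certain Steinberg symbols detect even ideal classes. Elliptic units and their moments are the subject of \S\ref{sec2}. In \S\ref{sec3} we form Dedekind sums from them and construct the polynomial $P$. The linear equations satisfied by $P$ are studied in \S\ref{sec4}. The results on $K_*(\Z)$ are proved in \S\ref{sec5}, and \S\ref{sec6} contains their consequences for class groups.

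\tableofcontents

\section{Class groups and Steinberg symbols}\label{sec1}

\subsection{Eigenspaces}

\begin{nota}
Number fields are subfields of $\CC$, and $\iota$ denotes the action of complex conjugation. We put $\theta=\sqrt{-3}$ and $F=\Q(\theta)$. We let $\cO$ be the ring of integers of $F$, $\chi$ its quadratic character, and $\Nm\alpha=\alpha\bar\alpha$.

For a prime $p\ge5$, let $M=F(\mu_p)$ and $\Delta=\Gal(M/F)=\FF_p^\times$, and let $\omega\colon\Delta\to\Z_p^\times$ be the Teichm\"uller character. If $V$ is a $\Z_p[\Gal(M/\Q)]$-module, $V^{(i)}$ is the part on which $\Delta$ acts by $\omega^i$, and $V^{(i)}_\pm$ is the part of $V^{(i)}$ on which $\iota=\pm1$. Finally, $A$ is the $p$-part of the class group of $M$.
\end{nota}

\begin{defi}
Let $k\ge1$. A prime $p$ is \emph{$k$-large} if $p>2k+6$ and $3^j\not\equiv1\pmod p$ for $1\le j\le k+1$.
\end{defi}

Until the end of \S\ref{sec3} we fix $k\ge1$ and a $k$-large prime $p$.

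Let $S$ be a finite set of primes of $F$ containing those above $p$. For a finite extension $K$ of $F$, we write $\cO_{K,S}$ for its ring of $S$-integers. The decomposition group in $\Delta$ of a prime of $F$ is $\Delta$ if the prime divides $p$, and is generated by its norm otherwise. If $\omega^i$ is non-trivial on the decomposition group of every prime in $S$, then the divisors of $M$ supported above $S$ have no $\omega^i$-part. In that case
\begin{equation}\label{noS}
A^{(i)}=(\Z_p\otimes\Pic\cO_{M,S})^{(i)},\qquad
(\Z_p\otimes\cO_M^\times)^{(i)}=(\Z_p\otimes\cO_{M,S}^\times)^{(i)} .
\end{equation}

\subsection{The tame kernel}
The tame symbols $\partial_w$, normalized by $\partial_w\{a,b\}=a^{w(b)}$ when $a$ is a unit at $w$, fit into an exact sequence
\begin{equation}\label{loc}
0\to K_2(\cO_{K,S})\to K_2(K)\to\bigoplus_{w\nmid S}\FF_w^\times\to0 ,
\end{equation}
where $\FF_w$ is the residue field (see \S V.6 of \cite{Weibel}). The norm maps on $K_2$ are transitive and satisfy the projection formula. Moreover $\partial_w\circ N=\prod_{w'\mid w}N_{w'/w}\circ\partial_{w'}$, where $N_{w'/w}$ is the norm of residue fields (see Chapter 7 of \cite{GS}).

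By Theorem 6.1 of Tate \cite{Tate}, the elements of $K_2(M)$ killed by $p$ are the symbols $\{\zeta,a\}$ with $\zeta\in\mu_p$ and $a\in M^\times$. The snake lemma for multiplication by $p$ on \eqref{loc} therefore gives an \emph{injective} map
\[
\tau\colon\Pic(\cO_{M,S})\otimes\mu_p\longrightarrow K_2(\cO_{M,S})/p .
\]
Explicitly, if $\beta\in K_2(M)$ satisfies $\partial_w\beta=\zeta^{w(\mathfrak a)}$ for all $w\nmid S$, then $\tau(\mathfrak a\otimes\zeta)$ is the class of $p\beta$. The map $\tau$ commutes with $\Delta$, and with $\iota$ if $S$ is stable under $\iota$.

\begin{lem}\label{base}
We have $A^{(-1)}=0$.
\end{lem}

\begin{proof}
Let $S$ consist of the primes above $p$. By \eqref{noS}, the map $\tau$ embeds $A^{(-1)}\otimes\mu_p$ in $(K_2(\cO_{M,S})/p)^\Delta=K_2(\cO[1/p])/p=K_2(\cO)/p$. Tate proved that $K_2(\cO)=0$ (see the appendix to \cite{BT}).
\end{proof}

\subsection{Detecting ideal classes by symbols}
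The computation of $\{e,b\}$ in the next proof is a version of Theorem 2.4 of \cite{MS}.

\begin{prop}\label{detect}
Let $e\in\cO_M[1/3p]^\times$ represent a non-zero element of $(M^\times/M^{\times p})^{(-k)}$, and assume that $A^{(-k-1)}_+\ne0$. Then there exist
\begin{itemize}
\item a finite $\iota$-stable set $S$ of primes of $F$, containing those dividing $3p$,
\item a generator $\pi$ of a prime in $S$, with $\Nm\pi$ a primitive root modulo $p$,
\item a homomorphism $\rho_0\colon K_2(\cO_{M,S})\to\FF_p$ with $\rho_0\circ\iota=-\rho_0$,
\end{itemize}
such that $\rho_0\{e,\pi\}\ne0$.
\end{prop}

\begin{proof}
Let $\epsilon^p=e$ and $M'=M(\epsilon)$, and let $\sigma$ generate $H=\Gal(M'/M)$. By Kummer theory $M'/F$ is Galois and $\Delta$ acts on $H$ by $\omega^{k+1}$. Lift $\Delta$ to a subgroup of $\Gal(M'/F)$, and let $F'$ be its fixed field. If $A'$ is the $p$-part of the class group of $M'$, then $(A')^\Delta$ is the $p$-part of the class group of $F'$.

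Since $[M':F']=p-1$, the Hilbert $p$-class field of $F'$ is linearly disjoint from $M'$ over $F'$. By the Chebotarev theorem, the maximal $p$-quotient of the class group of $F'$ is generated by finitely many primes of absolute degree one, not dividing $3p$, whose Frobenius generates $\Delta$. Let $\pi_1,\dots,\pi_r$ generate the primes of $F$ below them, and put $\Pi=\pi_1\cdots\pi_r$. Each $\Nm\pi_i$ is a primitive root modulo $p$, and $(A')^\Delta$ maps to zero in $\Pic\cO_{M'}[1/\Pi]$. Let $S$ be the set of primes dividing $3p\Pi\bar\Pi$.

Choose $c\in A_+^{(-k-1)}$ not divisible by $p$. By class field theory, the cokernel of the norm $A'\to A$ is a quotient of $H$ as a $\Delta$-module. We have $\omega^{k+1}\ne\omega^{-k-1}$, so $c$ is the norm of a class $c'\in A'$ on which $\Delta$ acts by $\omega^{-k-1}$. Let $I$ be the augmentation ideal of the local ring $\Z_p[H]$, and put
\[
\nu=\frac1{p-1}\sum_{\delta\in\Delta}\omega(\delta)^{-k-1}\,(\delta\sigma\delta^{-1}-1)\in I .
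\]
Since $I/I^2\cong H$, we have $\nu\equiv\sigma-1$ modulo $I^2$. Thus $\nu$ is $\sigma-1$ times a unit. Also $\delta\nu\delta^{-1}=\omega(\delta)^{k+1}\nu$, so $\nu c'\in(A')^\Delta$. It follows that $(\sigma-1)c'$ vanishes in $\Pic\cO_{M'}[1/\Pi]$. If $\mathfrak c$ is an ideal in the class $c'$, there is therefore $\gamma\in M'^\times$ which generates $\sigma\mathfrak c/\mathfrak c$ away from $\Pi$. Its norm $b=N_{M'/M}\gamma$ lies in $\cO_M[1/\Pi]^\times$.

Put $\beta=N_{M'/M}\{\epsilon,\gamma\}$, so that $p\beta=\{e,b\}$. The element $\zeta=\sigma^{-1}(\epsilon)/\epsilon$ generates $\mu_p$, and for $w\nmid S$ we find
\[
\partial_w\beta=\prod_{w'\mid w}N_{w'/w}(\epsilon)^{w'(\sigma\mathfrak c)-w'(\mathfrak c)}
=\prod_{w'\mid w}N_{w'/w}(\zeta)^{w'(\mathfrak c)}=\zeta^{w(N_{M'/M}\mathfrak c)} .
\]
Hence the class of $\{e,b\}$ is $\tau(c\otimes\zeta)$. As $p$ is $k$-large, \eqref{noS} applies with $i=-k-1$. So this class is a non-zero element of $(K_2(\cO_{M,S})/p)^{(-k)}_-$.

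Choose $\rho_0$ which factors through the projection to this eigenspace and is non-zero on $\{e,b\}$. Because $\Delta$ acts on the class of $e$ by $\omega^{-k}$, the homomorphism $a\mapsto\rho_0\{e,a\}$ on $\cO_{M,S}^\times$ is $\Delta$-invariant. It is thus non-zero on $N_{M/F}b$, which is a sixth root of unity times a product of powers of the $\pi_i$. So it is non-zero on some $\pi_i$.
\end{proof}

\section{Moments of elliptic units}\label{sec2}

\subsection{Moments}
Let $E$ be the elliptic curve $y^2+y=x^3$, with invariant differential $\Omega=dx/(2y+1)$. It has good reduction outside $3$ and complex multiplication by $\cO$, normalized by $\alpha^*\Omega=\alpha\Omega$. We identify $E(\CC)$ with $\CC/\cO$, and $\cO/p$ with $E[p]$ by $t\mapsto t/p$. Complex conjugation acts on $E(\CC)$ by $z\mapsto\zeta\bar z$ for some $\zeta\in\mu_6$.

Let $L=F(E[p])$. The group $\Gal(L/F)$ embeds in $(\cO/p)^\times$, so its order is prime to $p$. By the Weil pairing, $L$ contains $M$ and $\alpha\in\Gal(L/F)$ restricts to $\Nm\alpha\in\Delta$.

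Fix a finite $\iota$-stable set $S$ of primes of $F$ containing those dividing $3p$, and a ring homomorphism from $\cO$ to $\FF=\FF_{p^2}$. Let $U=\FF\otimes\cO_{L,S}^\times$, written additively, with $\iota$ acting on the second factor. The class in $U$ of a unit $a$ is denoted by $\langle a\rangle$. Sixth roots of unity have class zero.

\begin{nota}
Each variable $X$ has a companion $\bar X$, an independent variable which we omit from lists of arguments. A linear substitution with $p$-integral coefficients in $F$ is always accompanied by the conjugate substitution on the companions. For instance, $G(\alpha X)$ means $G(\alpha X,\bar\alpha\bar X)$. We put $|X|^2=X\bar X$. The \emph{bidegree} of a monomial is the pair of its degrees in the unbarred and the barred variables.
\end{nota}

For a function $\phi$ on $E[p]$ with values in an abelian group $B$, we set
\[
\widehat\phi(X)=\sum_{t\in\cO/p}\exp(tX+\bar t\bar X)\otimes\phi(t) .
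\]
This is a polynomial with coefficients in $\FF\otimes B$, in which all terms of total degree at least $p$ are discarded. The same definition applies on $E[p]^2$, with two variables $X_1,X_2$. The transform takes convolution to multiplication. It kills constant functions, because a polynomial of degree less than $2p-2$ sums to zero over $\FF_p^2$.

\subsection{The generating series}
For $f\in L(E)^\times$ and a point $z$, let $n_f(z)$ be the order of $f$ at $z$. Let $f^*(z)\in L(z)^\times$ be its leading coefficient with respect to a local parameter whose differential at $z$ is $\Omega$. When taking transforms, we restrict $n_f$ and $f^*$ to $E[p]$.

\begin{defi}
The function $f$ is \emph{admissible} if its divisor is supported on $E[p]$, if $f^*(0)\in\cO_{L,S}^\times$, and if $Q_f=\widehat{n_f}$ is homogeneous of degree $2$.
\end{defi}

There are admissible functions with $Q_f=(X+\bar X)^2$ and with $Q_f=|X|^2$. Indeed, the transforms of divisors supported on $E[p]$ form a ring. Taking logarithms shows that this ring contains each $tX+\bar t\bar X$, and hence also $\sum_{\zeta\in\mu_3}(\zeta X+\bar\zeta\bar X)^2=6|X|^2$. A divisor whose transform is homogeneous of degree $2$ has sum zero and degree divisible by $p$. It becomes principal after adding a multiple of $p[0]$, and we can arrange $f^*(0)=1$.

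Let $f$ be admissible, and let $w$ be a finite place of $\bar\Q$ not above $S$. Reduction at $w$ is injective on the torsion points whose annihilator in $\cO$ is prime to $w$. Since $f^*(0)$ is a unit, the divisor of $f$ on the smooth model at $w$ has no vertical component. So, if $z$ is such a torsion point and $T=-x/y$ is the parameter of the formal group, then $f^*(z)$ is a unit at $w$ and
\begin{equation}\label{formal}
f(z+\xi)=f^*(z)\,T(\xi)^{n_f(z)}\bigl(1+c_1T(\xi)+c_2T(\xi)^2+\cdots\bigr)
\end{equation}
for $\xi$ in the formal group, with $w$-integral coefficients $c_i$. In particular $f^*$ maps $E[p]$ to $\cO_{L,S}^\times$.

In the rest of this section, $\approx$ denotes equality in degrees at most $p-3$. Note that $2k+4\le p-3$.

\begin{lem}\label{G}
There is a unique polynomial $G(X)=\sum_{a+b\le p-5}g_{a,b}X^a\bar X^b$ with coefficients in $U$ such that $\widehat{f^*}\approx Q_f\,G$ for every admissible $f$. We have $g_{a,b}=0$ unless $6\mid a-b$, and $\iota g_{a,b}=g_{b,a}$.
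\end{lem}

\begin{proof}
Let $f,h$ be admissible and $t\in E[p]$. Weil reciprocity for $f(t-z)$ and $h(z)$ reads
\[
\prod_{s\in E[p]} f^*(t-s)^{n_h(s)}=\pm\prod_{s\in E[p]}h^*(s)^{n_f(t-s)} .
\]
Hence $Q_h\widehat{f^*}=Q_f\widehat{h^*}$. When $Q_f=|X|^2$ and $Q_h=(X+\bar X)^2$, which are coprime, this shows that $\widehat{f^*}\approx Q_fG$ for a unique $G$. The same identity then gives $\widehat{h^*}\approx Q_hG$ for every admissible $h$.

For $\zeta\in\mu_6$ the function $f(\zeta^{-1}z)$ is admissible, and comparing it with $f$ gives $G(\zeta X)=G(X)$. This is the first symmetry. Since $E$ and $\Omega$ are defined over $\Q$, the complex conjugate of $f$ is admissible, and its leading coefficients are the conjugates of those of $f$ at the conjugate points. This gives the second.
\end{proof}

The $g_{a,b}$ are a version modulo $p$ of Soul\'e's elliptic elements \cite{SouleEll}.

\begin{lem}\label{dist}
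Let $\pi$ generate a prime in $S$ not dividing $p$, let $f$ be admissible, and put $f^{(\pi)}(z)=\prod_{0\ne\xi\in E[\pi]}f(z+\xi)$. Then $f^{(\pi)}$ maps $E[p]$ to $\cO_{L,S}^\times$, and
\[
\widehat{f^{(\pi)}}(X)\approx Q_f(X)\,\bigl(G(X/\pi)-G(X)+\langle\pi\rangle\bigr).
\]
\end{lem}

\begin{proof}
The first claim follows from the discussion of \eqref{formal}. Define $h\in L(E)^\times$ by $h(\pi z)=f(z)f^{(\pi)}(z)$. Its divisor is supported on $E[p]$, and for $t\in E[p]$ we have
\[
n_h(\pi t)=n_f(t),\qquad h^*(\pi t)\,\pi^{n_f(t)}=f^*(t)\,f^{(\pi)}(t).
\]
So $h$ is admissible, with $Q_h(X)=Q_f(\pi X)$. The transform of $t\mapsto h^*(\pi t)$ is $\widehat{h^*}(X/\pi)\approx Q_f(X)G(X/\pi)$, and the formula follows.
\end{proof}

\subsection{The diagonal coefficient}
The coordinate $x$ has divisor $E[\theta]-3[0]$, so its values at the non-zero points of $E[p]$ are units outside $3p$. We put
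\[
u_a=\prod_{t\in\cO/p,\ \Nm t=a}x(t)\quad(a\in\FF_p^\times),\qquad e=\prod_{a=1}^{p-1}u_a^{a^k}.
\]
An element $\alpha\in\Gal(L/F)$ sends $u_a$ to $u_{a\Nm\alpha}$. Thus $e\in\cO_M[1/3p]^\times$, and its class lies in $(M^\times/M^{\times p})^{(-k)}$.

\begin{lem}\label{diag}
In $U$ we have $\langle e\rangle=(k!)^2(3^{-k}-3)\,g_{k,k}$.
\end{lem}

\begin{proof}
Let $f$ be admissible with $Q_f\ne0$. The functions $\prod_s x(z-s)^{n_f(s)}$ and $f^{(\theta)}/f^2$ have the same divisor, so their ratio is constant. Taking transforms of leading coefficients, we obtain from Lemma \ref{dist}
\[
Q_f\,\widehat{x^*}\approx Q_f\,\bigl(G(X/\theta)-3G(X)+\langle\theta\rangle\bigr).
\]
Cancel $Q_f$ and compare the coefficients of $|X|^{2k}$.
\end{proof}

\begin{nota}
Let $b_k$ be the absolute value of the numerator of $\zeta(-k)$ if $k$ is odd, and of $L(-k,\chi)$ if $k$ is even. It is a positive integer.
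\end{nota}

We shall use the theorem of Mazur and Wiles that was conjectured by Gras (see \cite{MW}, and \S3.2 of \cite{Rubin}), in the following case. Let $\psi\ne1$ be an even character of $\Gal(M/\Q)$, of conductor $m$, and let $\zeta_m=\exp(2\pi i/m)$. Then the submodule generated by
\[
c_\psi=\sum_{a\in(\Z/m)^\times}\psi(a)\otimes(1-\zeta_m^a)
\]
in the $\psi^{-1}$-eigenspace of $\Z_p\otimes\cO_M^\times$ has index equal to the order of the $\psi^{-1}$-eigenspace of $A$.

\begin{prop}\label{primitive}
If $A_+^{(-k)}=0$ and $p\nmid b_k$, then $e$ is not a $p$-th power in $M$.
\end{prop}

\begin{proof}
Embed $\Q(\mu_{p-1})$ in $\Q_p$, so that $\eta=\omega^k$ is also a complex Dirichlet character. Let $\eta_+$ be the even one and $\eta_-$ the odd one of the characters $\eta$ and $\eta\chi$.

For $z\notin\cO$, the continuation of $\sum_{\lambda\in\cO}|z+\lambda|^{-2s}$ vanishes at $s=0$. By Kronecker's second limit formula, its derivative there is $-2\varphi(z)$, where $\varphi$ is the logarithm of the absolute value of the Siegel function (see \cite{Stark}). Hence
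\[
L(0,\eta_-)L'(0,\eta_+)=L_F'(0,\eta\circ\Nm)=-\frac13\sum_{t\in(\cO/p)^\times}\eta(\Nm t)\,\varphi(t/p).
\]
The function $\varphi$ is a Green function of $\CC/\cO$, with singularity $\log|z|$. So $\log|x(z)|-\varphi(\theta z)+3\varphi(z)$ is harmonic on $E(\CC)$, and therefore constant. We also have $L'(0,\eta_+)=-\frac12\sum_a\eta_+(a)\log|1-\zeta_m^a|$, where $m$ is the conductor of $\eta_+$. Together, these show that the two sides of
\begin{equation}\label{factor}
\sum_{a\in\FF_p^\times}\eta(a)\otimes u_a=\frac32\bigl(\eta(3)^{-1}-3\bigr)\,L(0,\eta_-)\,c_{\eta_+}
\end{equation}
have the same image under the linear form $\log|\cdot|$. Both lie in the $\eta^{-1}$-eigenspace of $\Delta$ on $\Q(\mu_{p-1})\otimes\cO_M[1/3p]^\times$. By \eqref{noS} and the unit theorem, this eigenspace is a line. The form $\log|\cdot|$ is non-zero on it, because $L'(0,\eta_+)\ne0$. So \eqref{factor} holds in this line, and hence in $(\Z_p\otimes\cO_M[1/3p]^\times)^{(-k)}$, which is free of rank one since $\omega^{-k}\ne\omega$.

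As $A_+^{(-k)}=0$, the element $c_{\eta_+}$ generates this module. The factor $\eta(3)^{-1}-3$ is a $p$-adic unit because $p$ is $k$-large. By the Kummer congruences, $L(0,\eta_-)$ is congruent modulo $p$ to $\zeta(-k)$ for odd $k$ and to $L(-k,\chi)$ for even $k$, so it is a unit too. The left side of \eqref{factor} is therefore a generator, and it is congruent to $e$ modulo $p$.
\end{proof}

\section{Dedekind sums with values in \texorpdfstring{$K_2$}{K2}}\label{sec3}

We keep the notation of \S\ref{sec2}. Fix an admissible $f$ with $Q_f=|X|^2$, and write $n=n_f$. Put $\cK=\Z_{(p)}\otimes K_2(L)$ and $\cK_S=\Z_{(p)}\otimes K_2(\cO_{L,S})$. Throughout this section, symbols and tame symbols are localized at $p$. In particular $\{a,a\}=0$, and $\{\zeta,a\}=0$ for $\zeta\in\mu_6$.

Let $\Sigma$ be a finite Galois-stable set of points of a variety over $L$, and let $a(z),a'(z)\in L(z)^\times$ be Galois-equivariant functions on it. We write $\sum_{z\in\Sigma}\{a(z),a'(z)\}$ for the sum over the Galois orbits of the norms $N_{L(z)/L}\{a(z),a'(z)\}$. Transitivity and the projection formula give
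\begin{equation}\label{product}
\sum_{(z,z')\in\Sigma\times\Sigma'}\{a(z),a'(z')\}=\Bigl\{\prod_{z\in\Sigma}a(z),\prod_{z'\in\Sigma'}a'(z')\Bigr\}.
\end{equation}

\subsection{Definition and integrality}
For $0\ne d\in\cO$, put $f_d(z)=f^*(z)\,d^{-n(z)}$. For a primitive vector $v\in\cO^2$, put $\delta_v=\sum_{t\in E[p]}n(t)[tv]\in\Z[E[p]^2]$. Its transform is $|v\cdot X|^2\neq 0$, where $X=(X_1,X_2)$. So a convolution of at most three elements $\delta_v$ is non-zero modulo $p$.

\begin{defi}
Let $v,v'\in\cO^2$ be primitive, with $d=\det(v,v')\ne0$. The \emph{Dedekind sum} $\cD_{v,v'}\colon E[p]^2\to\cK$ is given by
\[
\cD_{v,v'}(u)=\sum_{\substack{(z,z')\in E^2\\ zv+z'v'=u}}\{f_d(z),f_d(z')\}.
\]
\end{defi}

We have $\cD_{v',v}=-\cD_{v,v'}$, and $\cD_{gv,gv'}(gu)=\cD_{v,v'}(u)$ for $g\in\GL_2(\cO)$.

\begin{lem}\label{integral}
There is $\kappa\in\cK$, unique modulo $\cK_S$, such that $\cD^0_{v,v'}=\cD_{v,v'}-\kappa\,\delta_v*\delta_{v'}$ takes values in $\cK_S$. If $d$ is an $S$-unit, we may take $\kappa=0$.
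\end{lem}

\begin{proof}
Uniqueness holds because $\delta_v*\delta_{v'}$ is non-zero modulo $p$. For existence we may assume $v=(\alpha,d)$ and $v'=(1,0)$, with $\alpha$ prime to $d$. Let $w\nmid S$ be a place of $L$. We claim that
\begin{equation}\label{tame}
\partial_w\cD_{v,v'}=\begin{cases}0&\text{if }w\nmid d,\\ (\delta_v*\delta_{v'})\,\partial_w\{d,\alpha\}&\text{if }w\mid d.\end{cases}
\end{equation}
The lemma then follows from the surjectivity in \eqref{loc}.

All the points in the sum are killed by $pd$. If $w\nmid d$, all entries are therefore units above $w$, by \eqref{formal}.

Suppose $w\mid d$, and let $\mathfrak q$ be the prime of $F$ below $w$. Write $d=d'd''$, where $d'$ generates a power of $\mathfrak q$ and $d''$ is prime to $\mathfrak q$. A generator of $\mathfrak q$ reduces to the Frobenius endomorphism (see \S II.10 of \cite{Silverman}), so $E[d']$ lies in the formal group at every place above $w$. The solutions of $zv+z'v'=u$ can be written uniquely as $(z+\xi,z'-\alpha\xi)$, where $(z,z')$ is a solution killed by $pd''$ and $\xi\in E[d']$.

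Fix such a pair $(z,z')$, with field of definition $L'$, and a place $w'\mid w$ of $L'$. Put $r=n(z)$, $r'=n(z')$, $a=f^*(z)$ and $a'=f^*(z')$. We compute the tame symbol at $w'$ of
\[
\sum_{\xi\in E[d']}\{f_d(z+\xi),f_d(z'-\alpha\xi)\},
\]
the sum being taken over $L'$. The term $\xi=0$ is $\{ad^{-r},a'd^{-r'}\}$, and it has the same tame symbol as $-\{d,(a')^{r}a^{-r'}\}$. For $\xi\ne0$, formula \eqref{formal} shows that the entries are $aT(\xi)^r$ and $a'(-\alpha T(\xi))^{r'}$ up to principal units, which do not affect tame symbols. The sum of these terms thus has the same tame symbol as
\[
\Bigl\{\prod_{\xi\ne0}T(\xi),\ (a')^{r}a^{-r'}\alpha^{rr'}\Bigr\}.
\]
By Weierstrass preparation for the series of multiplication by $d'$, the product of the $T(\xi)$ has the same valuation as $d'$, and so as $d$. The total is therefore $rr'\,\partial_{w'}\{d,\alpha\}$. It vanishes unless $z,z'\in E[p]$, in which case $L'=L$. Summing over $(z,z')$ gives \eqref{tame}.
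\end{proof}

Now fix a homomorphism $\rho\colon K_2(\cO_{L,S})\to\FF_p$ with $\rho\circ\iota=-\rho$. It extends to $\cK_S$, and defines an alternating $\FF$-bilinear form on $U$ by $(\langle a\rangle,\langle b\rangle)=\rho\{a,b\}$. Let $\Xi(v,v')$ be the rational function such that
\[
|v\cdot X|^2\,|v'\cdot X|^2\;\Xi(v,v')
\]
is the component of bidegree $(k+2,k+2)$ of the transform of $\rho\circ\cD^0_{v,v'}$. A different choice of $\kappa$ only changes the component of bidegree $(2,2)$. So $\Xi(v,v')$ is well defined, and $\Xi(v',v)=-\Xi(v,v')$.

Let $P(Y,Z)$ be the component of bidegree $(k,k)$ of $(G(Y),G(Z))$. That is,
\begin{equation}\label{shape}
P(Y,Z)=\sum_{0\le a,b\le k}r_{a,b}\,Y^a\bar Y^bZ^{k-a}\bar Z^{k-b}
\end{equation}
with $r_{a,b}=(g_{a,b},g_{k-a,k-b})$. By Lemma \ref{G} and the oddness of $\rho$,
\begin{equation}\label{sym}
r_{a,b}=0\ \text{ unless }6\mid a-b,\qquad r_{a,b}=-r_{b,a}=-r_{k-a,k-b}.
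\end{equation}
If $(v,v')$ is a basis of $\cO^2$, then $\cD_{v,v'}(tv+t'v')=\{f^*(t),f^*(t')\}$. In that case Lemma \ref{G} gives
\begin{equation}\label{basis}
\Xi(v,v')=P(v\cdot X,v'\cdot X).
\end{equation}

\subsection{The reciprocity law}

\begin{prop}\label{recip}
Let $v_1,v_2,v_3\in\cO^2$ be primitive and pairwise independent, with $(v_1,v_2)$ a basis. Then $\Xi(v_1,v_2)+\Xi(v_2,v_3)+\Xi(v_3,v_1)=0$.
\end{prop}

\begin{proof}
Take indices modulo $3$ and put $d_i=\det(v_{i+1},v_{i+2})$, so that $\sum d_iv_i=0$. For $u\in E[p]^2$, let $C_u\subset E^3$ be the curve $\sum z_iv_i=u$. It contains a point $(t_1,t_2,0)\in E[p]^3$. Since $d_3$ is a unit, the map $z\mapsto(t_1+d_1z,t_2+d_2z,d_3z)$ is an isomorphism from $E$ to $C_u$. In this parametrization the function $f(z_i)$ has order $n_i=n(z_i)$ and leading coefficient $f^*(z_i)d_i^{n_i}$.

The residue of $\{f(z_1),f(z_2),f(z_3)\}\in K_3^M(L(C_u))$ at a point of $C_u$ is therefore
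\begin{multline*}
\sum_i n_i\,\bigl\{f^*(z_{i+1})d_{i+1}^{n_{i+1}},\,f^*(z_{i+2})d_{i+2}^{n_{i+2}}\bigr\}\\
=\sum_i n_i\,\bigl\{f_{d_i}(z_{i+1}),f_{d_i}(z_{i+2})\bigr\}+n_1n_2n_3\sum_i\{d_i,d_{i+1}\}.
\end{multline*}
To check the equality, expand both sides. On each, the coefficient of $n_in_{i+1}$ is $\{d_{i+1}/d_i,f^*(z_{i+2})\}$.

By Suslin's reciprocity law (see \S7.4 of \cite{GS}), the norms of the residues add up to zero in $K_2(L)$. The points of $C_u$ with $z_i=t\in E[p]$ are the solutions of $z_{i+1}v_{i+1}+z_{i+2}v_{i+2}=u-tv_i$. Hence
\[
\sum_i\delta_{v_i}*\cD_{v_{i+1},v_{i+2}}=-\Bigl(\sum_i\{d_i,d_{i+1}\}\Bigr)\,\delta_{v_1}*\delta_{v_2}*\delta_{v_3}.
\]
It follows that $\sum_i\delta_{v_i}*\cD^0_{v_{i+1},v_{i+2}}=\kappa'\,\delta_{v_1}*\delta_{v_2}*\delta_{v_3}$ for some $\kappa'\in\cK$. The left side has values in $\cK_S$ and the triple convolution is non-zero modulo $p$, so $\kappa'\in\cK_S$.

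Apply $\rho$ and take transforms. The right side has bidegree $(3,3)$. The component of bidegree $(k+3,k+3)$ survives the truncation, since $2k+6<p$. On the left it equals $\prod_i|v_i\cdot X|^2$ times $\sum_i\Xi(v_{i+1},v_{i+2})$, so this sum is zero.
\end{proof}

\begin{cor}\label{euclid}
We have
\begin{equation}\label{three}
P(Y,Z)=P(Y,Y+Z)+P(Y+Z,Z).
\end{equation}
If $P=0$, then $\Xi(v,v')=0$ for all independent primitive $v,v'$.
\end{cor}

\begin{proof}
For \eqref{three}, use the vectors $(1,0)$, $(1,1)$, $(0,1)$ and \eqref{basis}.

For the second claim we use induction on $\Nm d$, where $d=\det(v,v')$. If $d$ is a unit, apply \eqref{basis}. Otherwise, complete $v$ to a basis $(v,v'')$. Since $\cO$ is Euclidean, we can add a multiple of $v$ to $v''$ so that $\Nm\det(v'',v')<\Nm d$. This determinant is non-zero, because $v'$ is primitive and $d$ is not a unit. Now apply Proposition \ref{recip} to $(v,v'',v')$.
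\end{proof}

\subsection{The Hecke relation}
Let $\pi$ generate a prime in $S$ not dividing $p$, and put $q=\Nm\pi$. For $a\in\cO$ prime to $\pi$, let $v=(a,\pi)$ and $v'=(1,0)$. We denote by $P_{a/\pi}(Y,Z)$ the function $\Xi(v,v')$ written in the coordinates $Y=v\cdot X$ and $Z=v'\cdot X$. The next identity is an analogue of the Petersson--Knopp identity for classical Dedekind sums \cite{Knopp}. Its last term is the constant term mentioned in the introduction.

\begin{prop}\label{hecke}
With $a$ running over representatives of $(\cO/\pi)^\times$, we have
\begin{multline*}
\sum_aP_{a/\pi}(Y,Z)+P(Y/\pi,Z)+P(Y,Z/\pi)\\
=(q+q^{-k})\,P(Y,Z)+(q^{-k}-q)\,(g_{k,k},\langle\pi\rangle)\,\bigl(|Y|^{2k}-|Z|^{2k}\bigr).
\end{multline*}
\end{prop}

\begin{proof}
Each $u\in E[p]^2$ is uniquely of the form $tv+t'v'$ with $t,t'\in E[p]$, and
\[
\cD_{v,v'}(tv+t'v')=\sum_{\xi\in E[\pi]}\{f_\pi(t+\xi),f_\pi(t'-a\xi)\}.
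\]
We may take $\kappa=0$. As $a$ and $\xi\ne0$ vary, $(\xi,-a\xi)$ runs once through the pairs of non-zero points of $E[\pi]$. By \eqref{product}, the sum of the right side over $a$ is
\[
(q-1)\{f_\pi(t),f_\pi(t')\}+\{f^{(\pi)}(t),f^{(\pi)}(t')\}.
\]
Apply $\rho$ and take the transform in $(t,t')$, with variables $(Y,Z)$. By Lemmas \ref{G} and \ref{dist}, $\sum_aP_{a/\pi}$ is the component of bidegree $(k,k)$ of
\begin{multline*}
(q-1)\bigl(G(Y)-\langle\pi\rangle,\,G(Z)-\langle\pi\rangle\bigr)\\
+\bigl(G(Y/\pi)-G(Y)+\langle\pi\rangle,\,G(Z/\pi)-G(Z)+\langle\pi\rangle\bigr).
\end{multline*}
Since $P(Y/\pi,Z/\pi)=q^{-k}P(Y,Z)$, the terms without $\langle\pi\rangle$ contribute
\[
(q+q^{-k})P(Y,Z)-P(Y/\pi,Z)-P(Y,Z/\pi).
\]
The others contribute $(g_{k,k},\langle\pi\rangle)(|Y|^{2k}-|Z|^{2k})$ times $-(q-1)+(q^{-k}-1)$.
\end{proof}

\begin{cor}\label{heckethree}
The polynomial $P$ satisfies
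\begin{multline}\label{eis}
P(\theta Y,Z)+P(Y,\theta Z)+\sum_\pm\bigl(P(\theta Y,Y\pm Z)+P(Y\pm Z,\theta Z)\bigr)\\
=(3^{k+1}+1)\,P(Y,Z).
\end{multline}
\end{cor}

\begin{proof}
Take $\pi=\theta$ and $a=\pm1$. Proposition \ref{recip} for $(a,\theta)$, $(0,1)$, $(1,0)$ gives
\[
P_{a/\theta}(Y,Z)=P\bigl(Y,(Y-aZ)/\theta\bigr)+P\bigl((Y-aZ)/\theta,Z\bigr).
\]
Both $g_{k,k}$ and $\langle\theta\rangle$ are fixed by $\iota$ and $\rho$ is odd, so $(g_{k,k},\langle\theta\rangle)=0$. Now multiply the identity of Proposition \ref{hecke} by $3^k$.
\end{proof}

We can now assemble the results of the first three sections.

\begin{thm}\label{criterion}
Let $k\ge1$, and let $p$ be a $k$-large prime not dividing $b_k$. Assume that $A_+^{(-k)}=0$ and $A_+^{(-k-1)}\ne0$. Then there is a non-zero polynomial \eqref{shape} over $\FF_{p^2}$ which satisfies \eqref{sym}, \eqref{three} and \eqref{eis}.
\end{thm}

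\begin{proof}
By Proposition \ref{primitive}, we may apply Proposition \ref{detect} to the unit $e$ of \S\ref{sec2}. We obtain $S$, $\pi$ and $\rho_0$. Construct $P$ from this set $S$ and from $\rho=\rho_0\circ N_{L/M}$. It remains to see that $P\ne0$.

We have $\rho\{e,\pi\}=[L:M]\,\rho_0\{e,\pi\}\ne0$, so $(g_{k,k},\langle\pi\rangle)\ne0$ by Lemma \ref{diag}. Also $q^{-k}-q\ne0$ in $\FF_p$, because $q$ is a primitive root. So the last term in Proposition \ref{hecke} is non-zero. If $P$ were zero, all the other terms would vanish by Corollary \ref{euclid}.
\end{proof}

\section{Odd period polynomials}\label{sec4}

\subsection{Vanishing in low weights}
In low weights the three-term relation alone leaves no solution.

\begin{prop}\label{low}
Let $k\le23$. Over a field of characteristic $p>2k+6$, a polynomial \eqref{shape} which satisfies \eqref{sym} and \eqref{three} is zero.
\end{prop}

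\begin{proof}
Suppose that $\Phi(x,y)=\sum r_{a,b}x^ay^b$ is non-zero. Let $m$ be the least total degree of a monomial in it, and let $6j$ be the largest value of $a-b$ among its monomials of degree $m$. By \eqref{sym}, $m$ is even, $j\ge1$ and $6j\le m\le2k$. Relation \eqref{three} reads
\[
\Phi(1+x,1+y)=\sum r_{a,b}\,x^ay^b\bigl(1-(1+x)^{k-a}(1+y)^{k-b}\bigr).
\]
So $\Phi(1+x,1+y)$ equals $-H$ plus terms of degree greater than $m+1$, where
\[
H=\sum_{a+b=m}r_{a,b}\,x^ay^b\bigl((k-a)x+(k-b)y\bigr).
\]
At most $2j$ of the coefficients $r_{a,b}$ in this sum are non-zero. The monomials they produce are distinct, since $6\mid a-b$, and $k-b\neq0$ when $b<a$. Thus $H$ is non-zero and has at most $4j$ monomials. Let $\ell$ be the multiplicity of $x+y$ in $H$. As $H$ is antisymmetric and of odd degree, $\ell$ is even. We bound $\ell$ from both sides.

A non-zero polynomial in one variable, of degree less than $p$ and with $s$ monomials, has no non-zero root of multiplicity $s$ or more, by the Vandermonde determinant. So $\ell<4j$, and hence $\ell\le4j-2$.

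Since $k\le23$, every monomial of $\Phi$ has $a-b\in\{\pm6,\pm12,\pm18\}$. So $\Phi$ is killed by a monic polynomial of degree $6$ in the operator $x\partial_x-y\partial_y$. Translation by $(1,1)$ turns this operator into $(\partial_x-\partial_y)+(x\partial_x-y\partial_y)$. Taking terms of lowest degree, we find $(\partial_x-\partial_y)^6H=0$. As $m+1<p$, this means that $H$, written in terms of $x+y$ and $x-y$, has degree at most $5$ in $x-y$. So $\ell\ge m-5$, and hence $\ell\ge m-4$.

We have shown that $6j-4\le m-4\le\ell\le4j-2$. This forces $j=1$, $m=6$ and $\ell=2$. But then
\[
H=r_{6,0}\bigl((k-6)(x^7-y^7)+kxy(x^5-y^5)\bigr),
\]
and $H(1,-1)=-12\,r_{6,0}\ne0$, which contradicts $\ell=2$.
\end{proof}

\subsection{A determinant in arbitrary weight}
Let $W_k$ be the group of polynomials \eqref{shape} with integer coefficients which satisfy \eqref{sym}. It has a basis indexed by the pairs $(a,b)$ with $0\le b<a$, $6\mid a-b$ and $a+b\le k$. The same basis spans the solutions of \eqref{sym} over any field of odd characteristic. With $J=\lfloor k/6\rfloor$, the rank of $W_k$ is at most
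\begin{equation}\label{rank}
\sum_{j=1}^J\Bigl(\frac k2-3j+1\Bigr)=\frac{J(k-1-3J)}2\le\frac{(k-1)^2}{24}.
\end{equation}

For $P\in W_k$, let $T_kP$ be the average of the left side of \eqref{eis} over the substitutions $Y\mapsto\zeta Y$, $\zeta\in\mu_6$. Averaging simply deletes the monomials with $6\nmid a-b$. The other two symmetries in \eqref{sym} are preserved, because $P(\pm Y,\pm Z)=P(Y,Z)$ and $\bar\theta=-\theta$.

In each monomial of $P$, both $a+b$ and $2k-a-b$ are even and positive. So replacing $Y$ by $\theta Y$, or $Z$ by $\theta Z$, multiplies it by an integer divisible by $3$. Thus $T_k$ maps $W_k$ to $3W_k$. We put
\[
D_k=\det\bigl(3^{k+1}+1-T_k\mid W_k\bigr).
\]

\begin{prop}\label{det}
We have $0<|D_k|\le2^{k^3/12}$. If $p\ge5$ and a non-zero polynomial \eqref{shape} over $\FF_{p^2}$ satisfies \eqref{sym} and \eqref{eis}, then $p$ divides $D_k$.
\end{prop}

\begin{proof}
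Such a polynomial lies in the kernel of $3^{k+1}+1-T_k$ on $\FF_{p^2}\otimes W_k$, which proves the last claim. Since $D_k\equiv1\pmod3$, we have $D_k\ne0$.

Give $\CC\otimes W_k$ the supremum norm on the unit polydisc in the four variables. By homogeneity, $T_k$ has norm at most $2\cdot3^k+4\cdot4^k$. The eigenvalues of $3^{k+1}+1-T_k$ are therefore at most $1+5\cdot3^k+4^{k+1}\le2^{2k+3}$ in absolute value. We conclude by \eqref{rank}, as $(2k+3)(k-1)^2\le2k^3$.
\end{proof}

\section{Application to the K-theory of the integers}\label{sec5}

For an odd prime $p$, let $C$ be the $p$-part of the class group of $\Q(\mu_p)$, and $C^{(i)}$ its $\omega^i$-eigenspace. If $p\ge5$ and $i$ is even, then $C^{(i)}\cong A_+^{(i)}$. We use two known results.
\begin{enumerate}
\item For odd $n\ge3$, the group $K_{2n-2}(\Z)$ is finite of odd order, and an odd prime $p$ divides this order if and only if $C^{(p-n)}\ne0$. This follows from the Quillen--Lichtenbaum conjecture, now a theorem (see \cite{Kurihara} and \S VI.10 of \cite{Weibel}).
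\item If $p<2^{31}$, then $C^{(i)}=0$ for all even $i$. This was verified by Hart, Harvey and Ong \cite{HHO}.
\end{enumerate}

\subsection{The possible primes}
For $n\ge3$, define the non-zero integer
\[
R_n=\prod_{1\le k\le n-2}(3^{k+1}-1)\,b_k\ \cdot\prod_{24\le k\le n-2}D_k .
\]

\begin{thm}\label{divides}
Let $n\ge3$ be odd. A prime which divides the order of $K_{2n-2}(\Z)$ is at most $2n+2$ or divides $R_n$.
\end{thm}

\begin{proof}
Let $p>2n+2$ be a prime not dividing $R_n$. For $1\le k\le n-2$, it is $k$-large and does not divide $b_k$. We have $A_+^{(-1)}=0$ by Lemma \ref{base}. Suppose that $A_+^{(-k)}=0$ for some $k$ in this range. If $A_+^{(-k-1)}$ were non-zero, Theorem \ref{criterion} would give a polynomial which is excluded by Proposition \ref{low} when $k\le23$, and by Proposition \ref{det} when $k\ge24$. By induction $C^{(p-n)}\cong A_+^{(1-n)}=0$, and we conclude by (1).
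\end{proof}

\subsection{Vanishing in degrees up to 40}
Table \ref{table} lists the first values of $b_k$. They are read off from $\zeta(-k)=-B_{k+1}/(k+1)$ and from
\[
\sum_{k\ge0}L(-k,\chi)\frac{t^k}{k!}=\frac1{1+2\cosh t}.
\]
For even $k$, the numbers $b_k/2$ are the numerators of Glaisher's $I$-numbers \cite{OEIS}.

\begin{table}[ht]
\begin{tabular}{rl@{\qquad}rl}
\toprule
$k$ & $b_k$ & $k$ & $b_k/2$\\
\midrule
$1,3$ & $1$ & $2$ & $1$\\
$5$ & $1$ & $4$ & $1$\\
$7$ & $1$ & $6$ & $7$\\
$9$ & $1$ & $8$ & $809$\\
$11$ & $691$ & $10$ & $1847$\\
$13$ & $1$ & $12$ & $55601$\\
$15$ & $3617$ & $14$ & $6921461$\\
$17$ & $43867$ & $16$ & $126235201$\\
$19$ & $174611$ & $18$ & $8806171927=7\cdot19\cdot7691\cdot8609$\\
\midrule
$21$ & $77683$ & $20$ & $2288629046003=241\cdot9496386083$\\
$23$ & $236364091$ & $22$ & $80348736972167$\\
\bottomrule
\end{tabular}
\medskip
\caption{The numerators $b_k$ for $k\le23$.}\label{table}
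\end{table}

\begin{thm}\label{main}
The group $K_{4j}(\Z)$ is zero for $1\le j\le10$.
\end{thm}

\begin{proof}
Here $n=2j+1\le21$, so $R_n$ divides $\prod_{k\le19}(3^{k+1}-1)b_k$. We have $3^{19}<2^{31}$ and $3^{20}-1=(3^{10}-1)(3^{10}+1)$. Together with Table \ref{table}, this shows that all prime factors of $R_n$ are less than $2^{31}$. By Theorem \ref{divides}, the same holds for the order of $K_{4j}(\Z)$. These primes are excluded by (1) and (2).
\end{proof}

\begin{rem}
For $j\le3$, Theorem \ref{divides} leaves only the primes $p\le13$, and the odd ones among them are regular. So this proof that $K_4(\Z)=K_8(\Z)=K_{12}(\Z)=0$ does not use (2), nor any other machine computation.
\end{rem}

\begin{prop}\label{next}
Every prime factor of the order of $K_{44}(\Z)$ divides $9496386083$. Every prime factor of the order of $K_{48}(\Z)$ divides $9496386083$ or $80348736972167$.
\end{prop}

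\begin{proof}
Argue as above with $n=23$ and $n=25$. The numbers $3^{21}-1$, $3^{22}-1$ and $3^{24}-1$ split into factors less than $2^{31}$, as differences of cubes or squares. So does $3^{23}-1=2\cdot47\cdot1001523179$. The remaining factors of $R_n$ are in Table \ref{table}.
\end{proof}

\subsection{A bound in all degrees}

\begin{thm}\label{bound}
Let $n\ge3$ be odd. Every prime factor of the order of $K_{2n-2}(\Z)$ is less than $2^{n^3/12}$.
\end{thm}

\begin{proof}
By Theorem \ref{main} we may assume $n\ge23$. The functional equations bound $|\zeta(-k)|$ and $|L(-k,\chi)|$ by $k!$. The numbers $2^{k+1}(2^{k+1}-1)\zeta(-k)$ and $3^{k+1}L(-k,\chi)$ are integers, so $b_k\le4^{k+1}k!$. Hence $2n+2$, $3^{k+1}-1$ and $b_k$ are less than $(4n)^n<2^{n^3/12}$ for $k\le n-2$. The factors $D_k$ are bounded by Proposition \ref{det}. Now apply Theorem \ref{divides}.
\end{proof}

\begin{rem}\label{limits}
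Our induction says nothing about a prime $p$ beyond the first $k$ for which $p$ fails to be $k$-large or divides $b_k$. The reason we stop at $K_{40}(\Z)$ is the factor $9496386083$ of $b_{20}$, which lies outside the range of \cite{HHO}. Theorem \ref{divides} reduces each further case to testing $C^{(p-n)}$ at an explicit finite list of primes. Guo and Tao \cite{GT} carried out a test of this kind, for another eigenspace, at a prime larger than $9496386083$. We have not carried out such tests, and we see no way to treat all $n$ at once by this method.
\end{rem}

\section{Arithmetic consequences}\label{sec6}

Among the even eigenspaces $C^{(p-n)}$ with $n\ge3$ fixed, vanishing for all $p$ was known for $n=3$ by Kurihara \cite{Kurihara} and for $n=5$ by \cite{DEKM}; see the introduction of \cite{GT} for a recent account. By fact (1) of \S\ref{sec5}, Theorems \ref{main} and \ref{bound} give the following.

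\begin{cor}
Let $p$ be an odd prime and $n\ge3$ an odd integer. Then $C^{(p-n)}=0$ if $n\le21$, and also if $n\le(12\log_2p)^{1/3}$.
\end{cor}

For most primes the range is much longer. Chen et al.\ \cite{Chen} obtained a statement of the following kind for the eigenspaces $C^{(i)}$ with $i$ even and small, which lie at the other end of the range of the conjecture.

\begin{cor}
Let $\varepsilon(p)$ tend to $0$ as $p\to\infty$. For a set of primes $p$ of density one, $C^{(p-n)}=0$ for all odd $n$ with $3\le n\le\varepsilon(p)\,p^{1/4}$.
\end{cor}

\begin{proof}
The estimates in the proof of Theorem \ref{bound} give $\log|R_N|=O(N^4)$, and $R_n$ divides $R_N$ for $n\le N$. Let $x\ge2N+2$. By Theorem \ref{divides}, a prime $p>x$ with $C^{(p-n)}\ne0$ for some odd $n\in[3,N]$ divides $R_N$. There are $O(N^4/\log x)$ such primes. For $N=o(x^{1/4})$ this is $o(x/\log x)$, a vanishing proportion of the primes between $x$ and $2x$.
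\end{proof}

\end{document}
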